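\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathsf{CC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\FNC}{\mathsf{FNC}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\PT}{\mathsf{P}}
\newcommand{\DSPACE}{\mathsf{DSPACE}}
\newcommand{\CCV}{\textnormal{\textsc{Ccv}}}
\newcommand{\LFMM}{\textnormal{\textsc{Lfmm}}}
\newcommand{\SM}{\textnormal{\textsc{Sm}}}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\dist}{dist}

\title{Cube-Root Parallel Time for the\\ Comparator Circuit Value Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
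The class $\CC$ consists of the problems reducible to the comparator circuit
value problem, and it lies between $\NL$ and $\PT$. The best known quantitative
form of the inclusion in $\PT$, due to Mayr and Subramanian, evaluates a
comparator circuit with $s$ gates in parallel time about $s^{1/2}$. We give a
deterministic algorithm that evaluates a comparator circuit with $s$ gates and
depth $d$ in parallel time $\min\{s^{1/3},d^{1/2}\}$ on polynomially many
processors. Here polylogarithmic factors are omitted, and the same bound holds
for space. We deduce that the lexicographical first maximal matching of a graph
with $n$ vertices and $m$ edges can be found in parallel time
$\min\{m^{1/3},n^{1/2}\}$, and that $R$ phases of the Gale--Shapley algorithm can
be carried out in parallel time $R^{1/2}$.
\end{abstract}

\tableofcontents

\section{Introduction}

A comparator gate receives two bits $p,q$ and returns them in sorted order, as
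$p\wedge q$ and $p\vee q$. Networks of such gates come from the study of sorting
\cite{Bat68}. Viewed as Boolean circuits, their distinguishing feature is that no
value can be copied. The comparator circuit value problem ($\CCV$) asks for the
bit that a given network, on a given input, leaves on a designated wire.

Mayr and Subramanian \cite{MS92,Sub94} studied the class $\CC$ of problems
reducible to $\CCV$. They showed that it contains $\NL$, and that lexicographical
first maximal matching ($\LFMM$) and stable marriage ($\SM$) are complete for it.
Cook, L\^e and Ye \cite{CLY11} proved that ten variants of these three problems
are equivalent under $\AC^0$ many-one reductions, and that
\begin{equation}\label{eq:chain}
\NL\subseteq\CC\subseteq\CC^{\mathsf{Subr}}\subseteq\CC^{*}\subseteq\PT .
\end{equation}
The three middle classes are the closures of $\CCV$ under $\AC^0$ many-one,
log-space and $\AC^0$ oracle reductions. Cook, Filmus and L\^e \cite{CFL14} later
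showed that they coincide, and gave oracle evidence that $\CC$ is incomparable
with $\NC$.

Our subject is the last inclusion in \eqref{eq:chain}. We ask how much parallel
time, on polynomially many processors, the complete problems require. For a
comparator circuit with $s$ gates, $w$ wires and depth $d$, the algorithms of Mayr
and Subramanian take time $\tO(\min\{s^{1/2},w,d\})$; see
\cite[Section~3]{MM00} for an exposition. For $\SM$ with preference lists of total
length $m$, Feder, Megiddo and Plotkin \cite{FMP00} obtained time $\tO(m^{1/2})$
by an interior point method. To our knowledge these exponents have not been
improved since. As a bound on space, $\tO(s^{1/2})$ is now known for all Boolean
circuits of size $s$, by the work of Williams \cite{Wil25} and Shalunov
\cite{Sha26}. We will prove the following.

\begin{theorem}\label{thm:main}
A comparator circuit with $s$ gates and depth $d$ can be evaluated
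deterministically in parallel time $\tO(\min\{s^{1/3},d^{1/2}\})$ on polynomially
many processors, and hence in space $\tO(\min\{s^{1/3},d^{1/2}\})$.
\end{theorem}

The table compares the resulting parallel times with the earlier ones, omitting
polylogarithmic factors. In the last row $R\le m$ is the number of phases taken by
the Gale--Shapley algorithm \cite{GS62} when all free men propose simultaneously.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Problem & Earlier bound & This paper\\
\hline
$\CCV$ with $s$ gates & $s^{1/2}$ & $s^{1/3}$\\
$\CCV$ of depth $d$ & $d$ & $d^{1/2}$\\
$\LFMM$ with $m$ edges & $m^{1/2}$ & $m^{1/3}$\\
$\LFMM$ with $n$ vertices & $n$ & $n^{1/2}$\\
$\SM$ & $\min\{m^{1/2},R\}$ & $R^{1/2}$\\
\hline
\end{tabular}
\end{center}
Seven of the ten problems of \cite{CLY11}, namely the variants of $\CCV$ and
$\LFMM$, thus have their worst-case exponent lowered from $1/2$ to $1/3$. For the
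three marriage problems we gain a polynomial factor whenever $R\le m^{1-\epsilon}$,
but we do not improve the worst case. Our results strengthen the last inclusion of
\eqref{eq:chain} quantitatively, and they do not separate or collapse any of the
classes in it. They do bear on the question of whether $\CCV$ is $\PT$-complete:
a reduction from general circuits with subquadratic growth in depth would put $\PT$
in space $n^{\eta}$ for every $\eta>0$ (Corollary~\ref{cor:P}).

The algorithm replaces the bits $0$ and $1$ by the numbers $2^{-\ell}$ and
$2^{\ell}$, and replaces each comparator by the \emph{soft} gate
\begin{equation}\label{eq:soft}
(u,v)\longmapsto\Bigl(\frac{uv}{u+v},\;u+v\Bigr).
\end{equation}
In Section~\ref{s:recip} we show that a circuit built from sums and reciprocals
can be evaluated approximately in parallel time proportional to the logarithm of
the range of its values, whatever its depth. In Section~\ref{s:drift} we show that
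the soft circuit imitates the Boolean one as soon as $\ell$ is about
$\min\{s^{1/3},d^{1/2}\}$. Only this second step uses the absence of fan-out. The
remaining sections combine the two steps and apply them to $\LFMM$ and $\SM$.

Several ingredients are borrowed. The outputs in \eqref{eq:soft} are the parallel
and series sums of electrical network theory \cite{AD69}, and are the usual
subtraction-free substitutes for minimum and maximum. That sums and reciprocals
preserve the right half-plane is basic to network synthesis \cite{Bru31} and to the
Heilmann--Lieb theorem \cite{HL72}. The use of logarithmically many Taylor
coefficients inside a region free of singularities is modelled on Barvinok's
interpolation method \cite{Bar16}. Path following was first applied to a
$\CC$-complete problem in \cite{FMP00}. The hyperbolic cosine potential comes from
balancing games \cite{Spe77}, and the exponent $1/3$ was suggested by the cubic
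bounds for spreading mass along a line in \cite{ALS89,PPT09}.

\section{Preliminaries}

\subsection{Parallel time}

Let $N$ be the length of the input. A \emph{round} is one application of a fixed
function in log-space uniform $\FNC$. An algorithm \emph{takes $T$ rounds} if it
reaches its answer after $T$ such applications, and all intermediate strings have
length polynomial in $N$. For polynomially bounded $T$ this gives uniform Boolean
circuits of polynomial size and depth $T\log^{O(1)}N$, and so the same parallel
time on polynomially many processors. It also gives an algorithm using space
$T\log^{O(1)}N$ \cite{Bor77}. We therefore count rounds.

We use the standard facts that iterated sums and products of integers, integer
division, and the inverse of a nonsingular rational matrix can be computed exactly
in $\FNC$ \cite{Csa76,Coo85}.

\subsection{Comparator circuits}

A comparator circuit consists of $w$ wires and a sequence of $s$ gates. A gate
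names two distinct wires, its \emph{min wire} and its \emph{max wire}, and replaces
their values $p,q$ by $p\wedge q$ and $p\vee q$ respectively. The gates cut the
wires into $w+2s$ \emph{segments}. To \emph{evaluate} the circuit on an input is to
find the value of every segment. Whether a proposed list of values is correct can be
checked gate by gate in one round. We assume $w+s\le N$, and to avoid trivial cases
we assume $s\ge2$.

The values of the segments do not change if we list the gates in another order,
provided the order along each wire is kept. We call such a listing
\emph{admissible}. The \emph{depth} is the least $d$ for which some admissible
listing splits into $d$ layers, each consisting of gates on disjoint pairs of
wires. We will need a more generous notion of layer.

\begin{definition}
A sequence of gates is a \emph{stage} if each of its gates touches at least one
wire that is touched by no earlier gate of the sequence. A circuit \emph{has $d$
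stages} if some admissible listing of its gates is a concatenation of $d$ stages.
A circuit is \emph{one-way of order $\nu$} if there is a set of $\nu$ wires which
contains the min wire of every gate and the max wire of none.
\end{definition}

Every layer is a stage, so a circuit of depth $d$ has $d$ stages.

\subsection{Notation}

The notation $\tO$ hides factors polylogarithmic in the input length. For vectors
$z,z'$ with positive entries we put $\dist(z,z')=\max_i|\ln(z_i/z_i')|$, which is a
metric. We write $\mathbf 1$ for the all-ones vector, and $[k=1]$ for the number
that is $1$ if $k=1$ and $0$ otherwise.

\section{Reciprocal circuits of small range can be evaluated quickly}\label{s:recip}

A \emph{reciprocal circuit} with $n$ nodes is given by sets
$P_i\subseteq\{1,\dots,i-1\}$ and rational numbers $b_i\ge0$ for $1\le i\le n$,
where $b_i>0$ if $P_i$ is empty. Its \emph{values} are the positive numbers
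\[
y_i=\frac{1}{b_i+\sum_{j\in P_i}y_j}\qquad(1\le i\le n).
\]
It has \emph{range $L$} if $2^{-L}\le y_i\le2^{L}$ for all $i$. No restriction is
placed on depth or fan-out.

\begin{theorem}\label{thm:recip}
Given a reciprocal circuit with $n$ nodes and an integer $L\ge1$ in unary, we can
compute in $O(L+\log n)$ rounds a positive rational vector $z$ with the following
property: if the circuit has range $L$, then $\dist(z,y)\le1$.
\end{theorem}

The plan is to add a parameter $t$ to every denominator. When $t$ is very large all
values are close to $1/t$, and when $t$ is very small they are close to $y$. We
will lower $t$ by a constant factor in each round. For $t>0$ and a positive vector
$z$, define the vector $c(t,z)$ by
\[
c_i(t,z)=z_i\Bigl(t+b_i+\sum_{j\in P_i}z_j\Bigr).
\]
Thus $z$ is the exact solution of the system in which the $i$th numerator is
$c_i(t,z)$ instead of $1$. We control rounding errors by keeping these numerators
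close to $1$. Before proving the theorem we need two lemmas.

\begin{lemma}\label{lem:dist}
For $t>0$ and positive vectors $z,z'$,
\[
\tfrac1n\dist(z,z')\le\dist\bigl(c(t,z),c(t,z')\bigr)\le2\dist(z,z').
\]
\end{lemma}

\begin{proof}
If $|\ln(z_j/z'_j)|\le\eta$ for all $j<i$, then the sums $t+b_i+\sum_{j\in P_i}z_j$
and $t+b_i+\sum_{j\in P_i}z'_j$ are within a factor $e^{\eta}$ of each other. This
gives the second inequality. It also gives, by induction on $i$, that
$|\ln(z_i/z_i')|\le i\cdot\dist(c(t,z),c(t,z'))$, and hence the first.
\end{proof}

\begin{lemma}\label{lem:step}
Suppose we are given a reciprocal circuit, a rational $t>0$, a positive rational
vector $z$, and the number $4^K$ in unary, where $K\ge1$ is an integer. In one round
we can compute a vector $z'$ such that each $z'_i$ has at most $2K+1$ significant
binary digits, $z_i/4\le z_i'\le2z_i$, and
\[
\dist\bigl(c(3t/4,z'),\,c(t,z)\bigr)\le6\cdot4^{-K}.
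\]
\end{lemma}

\begin{proof}
Let $c=c(t,z)$. For complex $h$ with $|h|<1$ define, by induction on $i$,
\[
D_i(h)=t(1-h)+b_i+\sum_{j\in P_i}Z_j(h),\qquad Z_i(h)=\frac{c_i}{D_i(h)} .
\]
The number $t(1-h)$ has positive real part, and so does the reciprocal of any number
with positive real part. By induction, every $D_i$ and $Z_i$ is holomorphic with
positive real part on the unit disc. Moreover $Z_i(0)=z_i$, the vector $Z(1/4)$ is
real and positive, and
\begin{equation}\label{eq:same}
c\bigl(3t/4,Z(1/4)\bigr)=c .
\end{equation}

Write $Z_i(h)=\sum_k\alpha_{i,k}h^k$. For $k\ge1$ and $0<\rho<1$ we have
\[
\alpha_{i,k}\rho^k=\frac1\pi\int_0^{2\pi}\operatorname{Re}Z_i(\rho e^{\mathrm i\theta})\,
e^{-\mathrm ik\theta}\,d\theta ,
\]
and the positive function $\operatorname{Re}Z_i(\rho e^{\mathrm i\theta})$ has mean
$z_i$. Letting $\rho\to1$ gives Carath\'eodory's inequality
\begin{equation}\label{eq:cara}
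|\alpha_{i,k}|\le2z_i .
\end{equation}
Let $\hat z_i=\sum_{k=0}^K\alpha_{i,k}4^{-k}$. By \eqref{eq:cara}, both $\hat z_i$
and $Z_i(1/4)$ lie in $[z_i/3,5z_i/3]$, and they differ by at most
$\frac23z_i4^{-K}$. Hence $\dist(\hat z,Z(1/4))\le2\cdot4^{-K}$. We obtain $z_i'$ by
rounding $\hat z_i$ down to $2K+1$ significant binary digits, so that
$z_i'\le\hat z_i\le(1+4^{-K})z_i'$. Then $z_i/4\le z_i'\le2z_i$ and
$\dist(z',Z(1/4))\le3\cdot4^{-K}$. The required inequality follows from
\eqref{eq:same} and Lemma~\ref{lem:dist}.

It remains to compute the coefficients $\alpha_{i,k}$ for $k\le K$ in $\FNC$. Write
$D_i(h)=\sum_k\beta_{i,k}h^k$. Then $\beta_{i,0}=c_i/z_i$, and
$\beta_{i,k}=\sum_{j\in P_i}\alpha_{j,k}-[k=1]\,t$ for $k\ge1$. Comparing the
coefficients of $h^k$ in $Z_iD_i=c_i$ gives, for $k\ge1$,
\begin{equation}\label{eq:linear}
\beta_{i,0}\,\alpha_{i,k}+z_i\sum_{j\in P_i}\alpha_{j,k}
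=[k=1]\,tz_i-\sum_{0<l<k}\alpha_{i,l}\,\beta_{i,k-l}.
\end{equation}
This is a linear system for $\alpha_{1,k},\dots,\alpha_{n,k}$ whose right side
involves only lower orders. Its matrix $M$ is triangular with positive diagonal and
does not depend on $k$. We compute $M^{-1}$ once, and then solve \eqref{eq:linear}
for $k=1,\dots,K$ in turn.

To bound the lengths of the numbers, let $Q$ be the product of the denominators of
$t$, of the $z_i$ and of the entries of $M^{-1}$. It has polynomially many bits. By
\eqref{eq:linear} and induction on $k\ge1$, the numbers $Q^{4k-1}\alpha_{i,k}$ and
$Q^{4k-1}\beta_{i,k}$ are integers, and by \eqref{eq:cara} they have polynomially many
bits. So each order takes polylogarithmic depth. Since $K$ is at most logarithmic in
the input length, the whole computation is in $\FNC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recip}]
Put $t_0=6n2^L$ and $t_j=(3/4)^jt_0$. Let $r$ be least with $t_r\le1/t_0$, so that
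$r=O(L+\log n)$. Let $K$ be least with $4^K\ge18nr$. Start from
$z^{(0)}=\mathbf 1/t_0$, obtain $z^{(j+1)}$ from $t_j$ and $z^{(j)}$ by
Lemma~\ref{lem:step}, and output $z=z^{(r)}$. The entries of every $z^{(j)}$ lie between
$4^{-r}/t_0$ and $2^r/t_0$, and for $j\ge1$ they have at most $2K+1$ significant
digits. Hence all numbers have polynomial length, whether or not the circuit has
range $L$.

Now suppose that it has range $L$. Then $b_i\le1/y_i\le2^L$, so
\[
1\le c_i(t_0,z^{(0)})=1+\frac{b_i}{t_0}+\frac{|P_i|}{t_0^2}\le1+\frac1{3n}.
\]
The $r$ steps move the vector of numerators through a total distance of at most
$6r4^{-K}\le1/(3n)$. Thus $\dist(c(t_r,z),\mathbf 1)\le2/(3n)$. On the other hand
$c_i(t_r,y)=1+t_ry_i$ lies in $[1,1+1/(6n)]$. It follows that
$\dist(c(t_r,z),c(t_r,y))\le1/n$, and Lemma~\ref{lem:dist} gives $\dist(z,y)\le1$.
\end{proof}

\section{Soft comparator circuits have small drift}\label{s:drift}

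Fix a comparator circuit, a Boolean input, and a real \emph{amplitude} $A>0$. The
\emph{soft computation} gives a wire the initial value $e^{A}$ if its input is $1$,
and $e^{-A}$ if its input is $0$. At each gate it applies \eqref{eq:soft}, placing
$uv/(u+v)$ on the min wire and $u+v$ on the max wire.

For example, take $e^A=16$. A gate sends $(16,1/16)$ to $(16/257,\,257/16)$, which
is very nearly the Boolean answer. But it sends $(16,16)$ to $(8,32)$, so a tie moves
both values by a factor of two. Our task is to show that such errors accumulate
slowly.

For a segment $\sigma$, let $x_\sigma$ be the natural logarithm of its soft value.
Let $x^*_\sigma$ be $A$ if its Boolean value is $1$, and $-A$ otherwise. The
\emph{error} of $\sigma$ is $\xi_\sigma=x_\sigma-x_\sigma^*$, and the \emph{drift} is
$\Delta=\max_\sigma|\xi_\sigma|$. All errors are initially zero, and none of these
quantities depends on the admissible listing.

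\begin{theorem}\label{thm:drift}
For a comparator circuit with $w$ wires and $s$ gates, and any input, the following
hold.
\begin{enumerate}
\item If the circuit has $d$ stages, then $\Delta\le4\sqrt{(d+\ln2w)\ln2w}$ for every $A$.
\item We have $\Delta\le2\bigl(s(\ln s+4)\bigr)^{1/3}$ for every $A$.
\item If the circuit is one-way of order $\nu$ and $A\ge14\sqrt\nu\,(\ln s+4)$, then
$\Delta\le A/2$.
\end{enumerate}
\end{theorem}

\subsection{The effect of one gate}

For $\gamma,p\ge0$ put
\[
\delta(\gamma)=\ln(1+e^{-\gamma}),\qquad g(p)=p+\delta(2p)=\ln(2\cosh p).
\]
The function $\delta$ is decreasing, with $0<\delta(\gamma)\le\min\{\ln2,e^{-\gamma}\}$.
The function $g$ is increasing, with $g(p)\ge\max\{p,\ln 2\}$. If a gate has input
segments $a,b$, we call $\gamma=|x_a-x_b|$ its \emph{gap}. The logarithms of its soft
outputs are
\begin{equation}\label{eq:loggate}
\min\{x_a,x_b\}-\delta(\gamma)\qquad\text{and}\qquad\max\{x_a,x_b\}+\delta(\gamma).
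\end{equation}

\begin{lemma}\label{lem:gate}
Suppose that a gate has gap $\gamma$ and that its input errors are $\mu\pm p$, with
$p\ge0$. Then its output errors are $\mu\pm p'$ for some $p'\ge0$ satisfying
\[
p'\le g(p)\qquad\text{and}\qquad
p'^2-p^2\le\delta(\gamma)\bigl(\gamma+\delta(\gamma)\bigr)\le1 .
\]
\end{lemma}

\begin{proof}
The gate preserves the sum of the two numbers $x$, by \eqref{eq:loggate}, and it
preserves the sum of the two numbers $x^*$. So the mean error $\mu$ is unchanged. Let
$\gamma^*=|x_a^*-x_b^*|$ and $q=|\gamma-\gamma^*|/2$. Since
$2p=|(x_a-x_b)-(x_a^*-x_b^*)|$, the triangle inequality gives $q\le p$. By
\eqref{eq:loggate},
\[
p'=\bigl|\delta(\gamma)+(\gamma-\gamma^*)/2\bigr| .
\]
If $\gamma\ge\gamma^*$, then $\gamma\ge2q$, and so $p'\le q+\delta(2q)=g(q)$.
Otherwise $p'=|\delta(\gamma)-q|\le\max\{\ln2,q\}\le g(q)$. In both cases $p'\le g(p)$.
Finally,
\[
p'^2=q^2+\delta(\gamma)^2+\delta(\gamma)(\gamma-\gamma^*)
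\le p^2+\delta(\gamma)\bigl(\gamma+\delta(\gamma)\bigr),
\]
and the last term is at most $\gamma e^{-\gamma}+(\ln2)^2\le1/e+(\ln 2)^2<1$.
\end{proof}

\subsection{The bound in terms of stages}

A gate pushes its two errors in opposite directions. In a convex potential the
first-order effects therefore cancel, as they do for a random walk.

\begin{proof}[Proof of Theorem~\ref{thm:drift}, Part 1]
Fix $0<\lambda\le1/2$. At any moment of the computation let $\Phi$ be the sum of
$\cosh(\lambda\xi)$ over the current errors $\xi$ of the $w$ wires. Initially $\Phi=w$.

Consider a gate as in Lemma~\ref{lem:gate}, and let $\xi$ be either one of its input
errors. The gate increases $\Phi$ by at most
$2\cosh(\lambda\mu)\bigl(\cosh(\lambda g(p))-\cosh(\lambda p)\bigr)$. We have
$\cosh(\lambda\mu)\le e^{\lambda p}\cosh(\lambda\xi)$. Using $g(p)-p\le e^{-2p}$,
$g(p)\le p+1$, and $\sinh a\le ae^a$ for $a\ge0$, we also have
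\[
\cosh(\lambda g(p))-\cosh(\lambda p)\le\lambda e^{-2p}\sinh(\lambda g(p))
\le\lambda^2(p+1)e^{-2p+\lambda(p+1)} .
\]
Since $\lambda\le1/2$, the increase in $\Phi$ is at most
\[
2\sqrt e\,\lambda^2(p+1)e^{-p}\cosh(\lambda\xi)\le4\lambda^2\cosh(\lambda\xi).
\]

For each gate of a stage, take $\xi$ to be the error on a wire that the stage has not
touched before. These wires are distinct for distinct gates, and each still has the
error it had when the stage began. So throughout the stage $\Phi$ is at most
$1+4\lambda^2$ times its value at the beginning of the stage. Hence
$\Phi\le we^{4\lambda^2d}$ at all times. As $\cosh(\lambda\xi)\ge e^{\lambda|\xi|}/2$,
we get
\[
\Delta\le\frac{\ln2w}{\lambda}+4\lambda d .
\]
Now take $\lambda=\frac12\sqrt{\ln2w/(d+\ln2w)}$. Each of the two terms is then at
most $2\sqrt{(d+\ln2w)\ln2w}$.
\end{proof}

\subsection{The bounds in terms of gates and wires}

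Let $E$ be the maximum, over all moments of the computation, of the sum of the squares
of the $w$ current errors. The two wires of a gate contribute $2\mu^2+2p^2$ to this
sum, so Lemma~\ref{lem:gate} gives
\begin{equation}\label{eq:energy}
E\le2\sum_{\text{gates}}\delta(\gamma)\bigl(\gamma+\delta(\gamma)\bigr)\le2s .
\end{equation}
By itself this only shows that $\Delta\le\sqrt{2s}$. To do better we use the fact that
a gate can enlarge an error appreciably only if its other input has nearly the same
error.

\begin{lemma}\label{lem:cube}
Let $\kappa=(\ln s+4)/2$. Then $\Delta\le2(\kappa E)^{1/3}$.
\end{lemma}

\begin{proof}
We may assume $E>0$. For $0\le k\le w$, let $S_k(j)$ be the sum of the $k$ largest
current errors after $j$ gates, and let $T_k=\max_jS_k(j)$. Since the errors start at
zero and their total never changes, we have $T_k\ge0$ and $T_0=T_w=0$. The
Cauchy--Schwarz inequality gives $T_k\le\sqrt{kE}$.

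\medskip\noindent\textbf{Claim:} For $0<k<w$ we have
$T_k\le\frac12(T_{k-1}+T_{k+1})+\kappa$.
\medskip

Put $B=\frac12(T_{k-1}+T_{k+1})+\frac12\ln s+1$. We show that
\begin{equation}\label{eq:topk}
S_k(j+1)\le\max\{S_k(j)+1/s,\;B\}.
\end{equation}
Let gate $j+1$ have input errors $\mu\pm p$, and choose a set of $k$ wires whose errors
after this gate add up to $S_k(j+1)$. If the set contains both wires of the gate or
neither, then its sum was the same before the gate, and \eqref{eq:topk} holds.
Otherwise it consists of one wire of the gate and $k-1$ other wires. Let $U$ be the
total error on those other wires. By Lemma~\ref{lem:gate},
\[
S_k(j+1)\le U+\mu+g(p).
\]
Looking at the errors before the gate, we see that
\[
U\le T_{k-1},\qquad U+\mu+p\le S_k(j),\qquad U+2\mu\le T_{k+1}.
\]
If $p\ge\frac12\ln s$, then $g(p)\le p+1/s$, and the middle inequality gives
$S_k(j+1)\le S_k(j)+1/s$. If $p<\frac12\ln s$, then $g(p)\le\frac12\ln s+1$, and
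averaging the outer inequalities gives $S_k(j+1)\le B$. This proves \eqref{eq:topk}.
Since $S_k(0)=0\le B$, induction yields $S_k(j)\le B+j/s\le B+1$, which is the Claim.

The Claim says that the sequence $T_k+\kappa k^2$, for $0\le k\le w$, is convex. It
vanishes at $k=0$, so its value at $1$ is at most $1/k$ times its value at $k$. That is,
\[
T_1\le T_k/k+\kappa(k-1)\qquad(1\le k\le w).
\]
Take $k=\min\{w,\lceil(E/\kappa^2)^{1/3}\rceil\}$. The second term is at most
$(\kappa E)^{1/3}$. The first is zero if $k=w$, and otherwise it is at most
$\sqrt{E/k}\le(\kappa E)^{1/3}$. Thus every error is at most $2(\kappa E)^{1/3}$. The
properties of a gate that we used remain true when all errors are negated, so the same
bound holds for their negatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drift}, Parts 2 and 3]
Part 2 is immediate from \eqref{eq:energy} and Lemma~\ref{lem:cube}.

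For Part 3, note from \eqref{eq:loggate} that a gate lowers the number $x$ on its min
wire by at least $\delta(\gamma)$. Each of the $\nu$ distinguished wires is never a max
wire, starts with $x\le A$, and ends with $x\ge-A-\Delta$. Therefore
\[
\sum_{\text{gates}}\delta(\gamma)\le\nu(2A+\Delta).
\]
If $\gamma\le\ln s$, then $\delta(\gamma)(\gamma+\delta(\gamma))\le(\ln s+1)\delta(\gamma)$.
If $\gamma>\ln s$, the same quantity is at most $e^{-\gamma}(\gamma+1)\le(\ln s+1)/s$.
So \eqref{eq:energy} gives
\[
E\le2(\ln s+1)\bigl(\nu(2A+\Delta)+1\bigr).
\]
Suppose for a contradiction that $\Delta>A/2$. Then $\Delta\ge1$ and
$\nu(2A+\Delta)+1\le6\nu\Delta$. By Lemma~\ref{lem:cube},
\[
\Delta^3\le8\kappa E\le48\,\nu\Delta(\ln s+4)^2 .
\]
Hence $\Delta<7\sqrt\nu\,(\ln s+4)\le A/2$, contrary to our assumption.
\end{proof}

\section{$\CCV$ can be solved in cube-root parallel time}

We now prove Theorem~\ref{thm:main} in the following more precise form. The algorithm
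is not told $d$ or $\nu$.

\begin{theorem}\label{thm:eval}
There is a deterministic algorithm that evaluates any comparator circuit with $s$ gates
in $O((s\log s)^{1/3}+\log N)$ rounds. If the circuit has $d$ stages, the algorithm takes
$O(\sqrt{d\log N}+\log N)$ rounds. If the circuit is one-way of order $\nu$, it takes
$O(\sqrt\nu\,\log N)$ rounds.
\end{theorem}

\begin{proof}
Let $\ell\ge4$ be an integer and let $A=\ell\ln2$, so that $A>2$. In one round we build a
reciprocal circuit with two nodes for each segment, holding its soft value and the
reciprocal of that value. For an initial segment these nodes have no predecessors, and
their constants $b_i$ are $2^{\ell}$ and $2^{-\ell}$ in the appropriate order. For a gate
with soft inputs $u,v$ we add four nodes with $b_i=0$. The first has the nodes for $u$ and
$v$ as its predecessors, and so holds $1/(u+v)$. The second has the nodes for $1/u$ and
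$1/v$ as its predecessors, and so holds $uv/(u+v)$. The other two hold the reciprocals of
these.

Apply Theorem~\ref{thm:recip} with $L=2\ell$. Assign the bit $1$ to a segment iff the
approximation to its soft value exceeds $1$, and check whether these bits form the correct
Boolean computation. This \emph{trial} takes $O(\ell+\log N)$ rounds.

A trial succeeds whenever $\Delta\le A/2$. In that case $|x_\sigma|\le3A/2$ for every segment
$\sigma$, so the reciprocal circuit has range $2\ell$, and we obtain each $x_\sigma$ to within
$1$. Also $x_\sigma$ has the sign of $x_\sigma^*$, and $|x_\sigma|\ge A/2>1$. So every bit is
assigned correctly.

The algorithm starts with $\ell=\max\{4,\lceil\log_2N\rceil\}$ and doubles $\ell$ until a trial
succeeds. The total number of rounds is proportional to the last value of $\ell$. The three
bounds now follow from the three parts of Theorem~\ref{thm:drift}. In particular $\ell$ stays
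polynomially bounded, and so do the lengths of all intermediate strings.
\end{proof}

The other two circuit problems of \cite{CLY11} are covered by the encodings used there. To
handle negation gates, represent a wire by two rails carrying its value and the complement of
its value. A comparator becomes two comparators, by De Morgan's laws, and a negation exchanges
the names of the rails. A three-valued computation is determined by the two Boolean computations
in which every input $*$ is replaced by $0$ and by $1$ respectively. Hence the bounds of
Theorem~\ref{thm:main} hold for both problems.

By \cite{CFL14}, $\CC$ is the class of languages decided by log-space uniform polynomial-size
comparator circuits whose wires are initialized with input bits, negated input bits and
constants. Theorem~\ref{thm:eval} therefore refines the last inclusion of \eqref{eq:chain} as
follows.

\begin{corollary}
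Let $a,b>0$ be rational. If a language is decided by such a family with $O(n^a)$ gates and depth
$O(n^b)$, then it has log-space uniform Boolean circuits of polynomial size and depth
$\tO(n^{\min\{a/3,\,b/2\}})$. In particular it can be decided in that much space.
\end{corollary}

The depth bound also restricts the form that a $\PT$-completeness proof for $\CCV$ is likely to
take.

\begin{corollary}\label{cor:P}
Suppose that for some rational $0<\epsilon<1$ there is an $\FNC$ many-one reduction from the
Boolean circuit value problem to $\CCV$ that sends instances of length $N$ and depth $d$ to
comparator circuits of depth at most $d^{2-\epsilon}\log^{O(1)}N$. Then for every $\eta>0$, each
language in $\PT$ has log-space uniform circuits of polynomial size and depth $O(n^\eta)$, and so
$\PT\subseteq\DSPACE(n^\eta)$.
\end{corollary}

\begin{proof}
Suppose that a language has uniform polynomial-size circuits of depth $\tO(n^b)$. To decide an
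input of length $n$, apply the reduction to this input and the $n$th circuit, and then apply
Theorem~\ref{thm:eval}. This gives uniform polynomial-size circuits of depth
$\tO(n^{b(1-\epsilon/2)})$. Every language in $\PT$ satisfies the supposition for some integer
$b$, and a constant number of repetitions brings the exponent below $\eta$.
\end{proof}

\section{Lexicographical first maximal matching}

Let $G$ be a graph, not necessarily bipartite, whose edges are listed in some order. The
\emph{greedy matching} is formed by scanning the list and taking each edge whose ends are both
still unmatched. When $G$ is bipartite and its edges are listed lexicographically, this is the
matching considered in \cite{CLY11}, and it answers all four matching problems defined there.

\begin{theorem}
The greedy matching of a graph with $n$ vertices and $m$ edges, listed in any order, can be
computed in $\tO(\min\{m^{1/3},n^{1/2}\})$ rounds.
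\end{theorem}

\begin{proof}
We apply the known reduction to $\CCV$ \cite{MS92,CLY11} to the bipartite double cover of $G$.
For each vertex $v$ take a wire $v$ with input $1$ and a wire $v'$ with input $0$. For each edge
$\{u,v\}$ in turn, add a gate with min wire $u$ and max wire $v'$, and a gate with min wire $v$
and max wire $u'$.

We show by induction that after each edge, wire $v$ carries $1$ iff $v$ is unmatched, and wire
$v'$ carries $1$ iff $v$ is matched. After the first gate for $\{u,v\}$, wire $u$ carries $1$ iff
$u$ was unmatched and $v$ was matched. This is exactly the condition for $u$ to remain unmatched.
Wire $v'$ carries $1$ iff $v$ was matched or $u$ was unmatched, which is exactly the condition for
$v$ to be matched now. The second gate acts symmetrically on the other two wires.

Thus $\{u,v\}$ is taken iff wires $u$ and $v$ both carry $1$ just before its two gates. The circuit
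has $2m$ gates and is one-way of order $n$, so the result follows from Theorem~\ref{thm:eval}.
\end{proof}

\section{The stable marriage problem}

We allow incomplete preference lists, and let $m\ge1$ be the number of mutually acceptable pairs.
In one \emph{phase} of the Gale--Shapley algorithm, every man who is not being held by a woman, and
who has not exhausted his list, proposes to the next woman on it. Each woman then holds the best
proposal she has received so far and rejects the others. When no more proposals are made, the held
proposals form the man-optimal stable marriage \cite{GS62}. Let $R\le m$ be the number of phases in
which some proposal is made.

\begin{theorem}\label{thm:sm}
For $1\le J\le N^{O(1)}$, the states of the Gale--Shapley algorithm after each of its first $J$
phases can be computed in $\tO(J^{1/2})$ rounds. Hence the man-optimal stable marriage can be found
in $\tO(R^{1/2})$ rounds.
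\end{theorem}

\begin{proof}
Let $X_j$ be the set of pairs along which a proposal is made in the first $j$ phases. Let
$Y_j\subseteq X_j$ be the set of those that have been rejected by the end of phase $j$, so that
$X_0=Y_0=\emptyset$. For each man, the pairs in $Y_j$ form an initial segment of his list. The
process is therefore described by two rules.
\begin{enumerate}
\item A pair is in $X_{j+1}$ iff it is first on the man's list, or its predecessor on his list is
in $Y_j$.
\item A pair is in $Y_{j+1}$ iff it is in $X_{j+1}$ and the woman prefers some other pair in
$X_{j+1}$.
\end{enumerate}

We build a comparator circuit with one stage for each phase. It begins with a wire for each pair,
with input $0$, representing $Y_0$. Suppose that the wires currently assigned to the pairs carry the
characteristic vector of $Y_j$.

The first rule needs no gates. For each man, we reassign the wire of each pair to the next pair on
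his list. We retire the wire of his last pair, and give his first pair a new wire with input $1$.
The assigned wires now represent $X_{j+1}$.

For the second rule, we give each woman a new wire with input $0$. We go through her pairs from best
to worst, and for each we add a gate whose min wire is the wire of the pair and whose max wire is her
new wire. Her wire always carries the disjunction of the bits seen so far. So the wire of a pair keeps
the value $1$ iff a better pair is also in $X_{j+1}$, and the assigned wires now represent $Y_{j+1}$.
The wire of each pair is touched by just one gate in this phase, so these gates form a stage.

The wire assigned to the $i$th pair of a man in phase $j$ depends only on the man and on $i-j$. Hence
the circuit for $J$ phases can be written down in one round. It has polynomial size and $J$ stages, and
Theorem~\ref{thm:eval} proves the first assertion. For the second, try $J=1,2,4,\dots$ until
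$Y_J=Y_{J-1}$, which happens at the latest when $J>R$. Then $X_{J+1}=X_J$, so no further proposal is
made, and $X_J\setminus Y_J$ is the man-optimal stable marriage.
\end{proof}

The woman-optimal marriage is found by exchanging the two sides. Since $R\le m$, Theorem~\ref{thm:sm}
recovers the bound of \cite{FMP00} without linear programming. Stopping the algorithm early, as in
\cite{FKPS10}, gives a statement that holds for every instance.

\begin{corollary}
For $1\le k\le m$, we can find in $\tO(\sqrt{m/k})$ rounds a set of fewer than $k$ men, together with a
stable marriage of the instance obtained by deleting them.
\end{corollary}

\begin{proof}
Simulate $J=\lceil m/k\rceil$ phases. At most $m$ proposals are ever made, so for some $0\le j\le J$ fewer
than $k$ men propose in phase $j+1$. Delete these men, who are unmatched in $X_j\setminus Y_j$, and return
this matching. Any remaining man has been rejected by every woman whom he prefers to his present situation,
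and each such woman holds a man she likes better. So there is no blocking pair.
\end{proof}

\section{Conclusion and future work}

Our algorithm draws on two separate properties of the soft gate. It preserves the right half-plane, which
lets us cross a constant part of the logarithmic range in every round. It also preserves the product of its
inputs, which keeps the necessary range small. The first property is shared by the soft versions of all
monotone circuits, so it is the second that distinguishes $\CCV$ from the general circuit value problem.

The most immediate open question is whether $\SM$ can be solved in parallel time $m^{1/2-\epsilon}$ in the
worst case. A stable marriage is a fixed point of a comparator network with $m$ gates \cite{Sub94}, but that
network has cycles, and the proof of Lemma~\ref{lem:cube} follows the gates in order.

We also do not know whether the exponents in Theorem~\ref{thm:main} can be lowered, or whether circuits with
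$w$ wires and polynomially many gates can be evaluated in parallel time $w^{1-\epsilon}$. If $\CCV$ could be
solved in space $N^\eta$ for every $\eta>0$, then $\CC=\PT$ would imply $\PT\subseteq\DSPACE(n^\eta)$ for
every $\eta>0$, with no assumption on the reduction.

Finally, the reductions in \cite{CLY11} are formalized in the theory $\mathsf{VCC}^*$, and we have made no
such claim for our algorithm. It uses exact matrix inversion, which is not known to be in $\CC$. It would be
interesting to find the weakest natural two-sorted theory that proves it correct.

\end{document}
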